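\documentclass[11pt]{amsart}
\usepackage[marginratio=1:1,height=620pt,width=410pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\hm}{\mathcal H}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\aug}{\operatorname{aug}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\DD}{\mathbb D}
\newcommand{\sD}{\mathsf D}
\newcommand{\LL}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Remainder estimates for the phase transition spectrum]{Remainder estimates for the phase transition spectrum of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the remainder in the Weyl law for the limit min-max values of the Allen-Cahn energy or, equivalently, for the volume spectrum $\{\omega_p\}$. We prove that every closed Riemannian surface satisfies $\omega_p=\sqrt{\pi\,{\rm Area}\cdot p}+O(1)$. The round sphere shows that this is optimal. In dimension $n\geq3$ we prove that the remainder is $O(p^{1/(3n)})$ for every metric and $O(1)$ for flat metrics. We also show that the spectrum of any closed manifold stays at bounded distance from a concave function of $p$.
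\end{abstract}

\maketitle

\section{Introduction}

Min-max theory attaches to a Riemannian manifold several nonlinear counterparts of the spectrum of the Laplacian. Their leading asymptotics have been determined in considerable generality. Much less is known about the error in these asymptotics.

This article deals with the spectrum introduced by Gaspar and Guaraco \cite{GG1}. Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $W$ be an even double-well potential as in \cite{GG1}, for instance $W(u)=(1-u^2)^2/4$. Put
$$E_\e(u)=\int_M\frac\e2|\nabla u|^2+\frac{W(u)}\e,\qquad c_\e(p)=\inf_A\sup_AE_\e,$$
where $A$ runs over the compact symmetric subsets of $H^1(M)\setminus\{0\}$ with cohomological index ${\rm Ind}_{\Z/2}(A)\geq p+1$. For small $\e$ these numbers are energies of solutions of the Allen-Cahn equation. The central estimate of \cite{GG1} is
$$C^{-1}p^{1/n}\le\liminf_{\e\to0}c_\e(p)\le\limsup_{\e\to0}c_\e(p)\le Cp^{1/n}.$$
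Our purpose is to replace it by an asymptotic formula with an error term, and to find the optimal error term on surfaces.

\subsection*{The analogy with the volume spectrum}
The same bounds were known for the $p$-widths $\omega_p(M)$ of the area functional, by work of Gromov \cite{Gromov}, Guth \cite{Guth} and Marques-Neves \cite{MN}. Later developments can be summarized as follows. We write $\sigma=\int_{-1}^1\sqrt{W/2}$.

\subsection*{Theorem A} {\it
\begin{enumerate}
\item The limit $l_p(M)=\frac1{2\sigma}\lim_{\e\to0}c_\e(p)$ exists and equals $\omega_p(M)$ (Gaspar-Guaraco \cite{GG1} and Dey \cite{Dey}; see \cite{CM} for $n=2$).
\item There is a constant $a_n>0$ such that $l_p(M)=a_n\Vol(M)^{\frac{n-1}n}p^{\frac1n}+o(p^{\frac1n})$ (Liokumovich-Marques-Neves \cite{LMN}, Gaspar-Guaraco \cite{GG2}).
\item The unit sphere has $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$, so $a_2=\sqrt\pi$ (Chodosh-Mantoulidis \cite{CM}).
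\end{enumerate}}

De Rosa and Halavati \cite{DH} extended (2) to anisotropic energies, again with an error $o(p^{1/n})$. To our knowledge, a rate of convergence is available only where the whole spectrum has been computed. Among closed manifolds these are the round $S^2$, the round $\R\mathbb P^2$ and Zoll spheres \cite{CM,MK1,MK2}, and the flat two-dimensional tori and their finite quotients, treated by Sun \cite{Sun}.

The eigenvalues of the Laplacian suggest what to aim for. The sharp form of Weyl's law \cite{Hor} says that $\sqrt{\lambda_p}$ differs from a multiple of $p^{1/n}$ by a bounded amount.

\subsection*{List of results and organization}
Our main result is the exact analogue of this statement on surfaces.

\subsection*{Theorem 1} {\it For every closed connected Riemannian surface $M$ there is a constant $C$ such that}
$$\Big|\,l_p(M)-\sqrt{\pi\,{\rm Area}(M)\,p}\,\Big|\le C\qquad\text{\it for all }p\geq 1.$$

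There is no assumption on the topology, the curvature or the geodesic flow. By Theorem A (3), the bound cannot be improved to $o(1)$. In higher dimensions we prove the following.

\subsection*{Theorem 2} {\it For every closed connected Riemannian manifold $M^n$ there is a constant $C$ such that
$$\Big|\,l_p(M)-a_n\Vol(M)^{\frac{n-1}n}p^{\frac1n}\Big|\le Cp^{\frac1{3n}}\qquad\text{for all }p\geq1.$$
If $M$ is flat, the right-hand side can be replaced by $C$.}

\medskip

The Lusternik-Schnirelmann inequality bounds the widths of a domain from below by those of its pieces. A rate of convergence requires a converse with a small loss. The difficulty is that nearly optimal sweepouts with different numbers of parameters need not fit together. In Section \ref{sec:price} we fix a price for each parameter, instead of fixing their number. This leads to a function $F(M,\lambda)$ which is additive under cutting, up to the area of the cut, and which determines the spectrum up to a bounded error.

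\subsection*{Theorem 3} {\it For every closed connected $M^n$ there is a constant $C$ such that
$$\Big|\,l_p(M)-\inf_{\lambda>0}\big(F(M,\lambda)+p\lambda^{1-n}\big)\Big|\le C\qquad\text{for all }p\geq1.$$
In particular, $l_p(M)$ is at bounded distance from a concave function of $p$.}

\medskip

Additivity and Theorem 3 are proved in Section \ref{sec:graphs}, by linear algebra on finite graphs. Theorem 2 is deduced in Section \ref{sec:all}. In Section \ref{sec:walls} we show that $F$ sees a nearly flat disc only through the distances between its boundary points. In Section \ref{sec:surf} we use this to turn perturbations of a metric into a homomorphism on a group of area-preserving maps, and Theorem 1 follows from Banyaga's theorem on that group. Two approximation arguments are left to the Appendix.

\subsection*{Remark 1} We do not prove that the remainder is bounded on curved manifolds of dimension $n\geq3$, and we do not know whether this is true. The exponent $1/(3n)$ comes from approximating $M$ by a polyhedron, and we do not claim that it is sharp. All our estimates concern the limit $\e\to0$.

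\subsection*{Remark 2} Several ideas come from elsewhere. The self-similarity of cubes is used as in \cite{LMN}. The filtration defining $F$ imitates the Upsilon invariant of knots \cite{OSS}. The number $\beta$ of Section \ref{sec:graphs} is a version of Usher's boundary depth, and Lemma \ref{product} adapts known arguments on filtered complexes \cite{UZ,PSS}. The Appendix follows the pattern of the interpolation theorems in \cite{MN,Dey}. Wall systems were used to discretize Finsler surfaces by Cossarini \cite{Cos}, and Burago-Ivanov \cite{BI} realized symplectic perturbations of lens maps by Finsler metrics. The idea of deriving a bounded remainder from Banyaga's theorem is due to Edtmair \cite{Ed}, who applied it to symplectic Weyl laws.

\subsection*{Notation} All chains have coefficients in $\Z/2$. We also use:

\medskip
\begin{tabular}{ll}
$|A|$, $A^c$ & the volume and the complement of a set $A$\\
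$\partial^*A$, $\nu_A$ & its reduced boundary and unit conormal\\
$\aug(c)$ & the number of $0$-dimensional terms of a chain $c$, modulo $2$\\
$C_n$ & a constant depending only on $n$, which may change\\
$\DD$ & the open unit disc in $\R^2$.
\end{tabular}
\medskip

The width $\omega_p(M)$ is the infimum of $\sup{\bf M}(\Phi)$ over flat-continuous maps $\Phi$ from a finite complex to the space of mod $2$ boundaries, with no concentration of mass and with $\Phi^*w^p\neq0$. Here $w$ is the class of the double cover $A\mapsto\partial A$ by sets of finite perimeter \cite{MN,MN2}. By Theorem A (1), we may work with $\omega_p$ throughout.

\section{Min-max with a price on the parameters}\label{sec:price}

\subsection{Perimeters}
A \emph{domain} is an open subset $\Omega$ of a closed Riemannian $n$-manifold, or a bounded open subset of $\R^n$, together with norms $\phi(x,\cdot)$ on its cotangent spaces. We require $\phi$ to be continuous and uniformly comparable to the ambient norm, which is the default choice. Put
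$$P(A;B)=\int_{B\cap\Omega\cap\partial^*A}\phi(x,\nu_A)\,d\hm^{n-1},\qquad P(A)=P(A;\Omega).$$
Subsets of $\Omega$ are taken modulo null sets, with the distance $|A\triangle B|$. The functional $P$ is lower semicontinuous and has compact sublevel sets. Moreover \cite[Theorem 16.3]{Maggi},
\begin{equation}\label{submod}
P(A)+P(B)-2P(A;\partial B)\le P(A\cap B)+P(A\cup B)\le P(A)+P(B).
\end{equation}
A domain in $\R^n$ is called a \emph{cell}. It has \emph{size at most $b$} if it lies in a cube of side $R$ and $\phi\le K|\cdot|$, with $KR^{n-1}\le b$. A finite disjoint union of cells is regarded as a cell, by translating them apart.

\subsection{Sweeps}
Consider an augmented chain complex $C$ with a basis, an involution $T$ permuting the basis, and a $T$-invariant energy $E\geq0$ on basis elements. A \emph{$k$-sweep} is a chain $z=z_0+\dots+z_k$, with $z_j\in C_j$, such that
$$\aug(z_0)=1,\qquad \partial z_j=(1+T)z_{j-1}\quad(1\le j\le k).$$
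By the Gysin sequence, a finite free $\Z/2$-complex $Y$ carries a $k$-sweep if and only if $w^k\neq0$ in $H^k(Y/T)$, where $w$ is the class of the double cover. For $\mu\ge0$ define
$$|c|_\mu=\max\{E(\tau)-\mu\dim\tau:\ \tau\text{ appears in }c\},\qquad \Upsilon_k(C,\mu)=\inf_{k\text{-sweeps }z}|z|_\mu,$$
with $|0|_\mu=-\infty$. The function $\Upsilon_k$ is nonnegative and nondecreasing in $k$. It is nonincreasing and $k$-Lipschitz in $\mu$.

For a domain $\Omega$, let $\mathcal R^\delta$ be the chain complex generated by the ordered tuples $(A_0,\dots,A_j)$ of sets of finite perimeter at mutual distances less than $\delta$. The energy of a tuple is $\max P(A_i)$, and $T$ takes complements. Define
$$U_k(\Omega,\mu)=\sup_{\delta>0}\Upsilon_k(\mathcal R^\delta,\mu),\qquad F(\Omega,\lambda)=\sup_kU_k(\Omega,\lambda^{1-n})\quad(\lambda>0).$$
The function $F$ is nondecreasing in $\lambda$.

Suppose that a uniformly continuous map $A\mapsto A'$, from subsets of $\Omega$ to subsets of $\Omega'$, commutes with complements and satisfies $P'(A')\le sP(A)+b$. Applying it to sweeps gives
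\begin{equation}\label{compare}
U_k(\Omega',s\mu)\le sU_k(\Omega,\mu)+b.
\end{equation}
In particular, a bi-Lipschitz diffeomorphism $\Omega\to\Omega'$ of Riemannian domains which stretches lengths by at most $t$ gives
\begin{equation}\label{scale}
F(\Omega',\lambda)\le t^{n-1}F(\Omega,t\lambda),
\end{equation}
with equality for a homothety of ratio $t$.

The following theorem is proved in the next section, together with Theorem 3.

\begin{theorem}\label{additive}
Let $\lambda>0$.
\begin{enumerate}
\item A cell of size at most $b$ satisfies $0\le F(\Omega,\lambda)\le C_nb\,(1+b^{1/(n-1)}\lambda)$.
\item Let $\Omega_1,\dots,\Omega_N$ be disjoint open subsets of a domain $\Omega$, each identified by a chart with a cell of size at most $b$. Then
$$\sum_iF(\Omega_i,\lambda)\le F(\Omega,\lambda)+C_nb.$$
\item If in addition $\Sigma=\Omega\setminus\bigcup\Omega_i$ has finite $\hm^{n-1}$ measure and $\phi\le K|\cdot|$, then
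$$F(\Omega,\lambda)\le\sum_iF(\Omega_i,\lambda)+K\hm^{n-1}(\Sigma).$$
\end{enumerate}
\end{theorem}

\subsection{Approximation by graphs}
Let $\Gamma$ be a finite graph with set of \emph{nodes} $V$ and nonnegative edge weights. A \emph{state} is a subset $u\subset V$, and its energy $E(u)$ is the total weight of the edges between $u$ and $u^c$. We have $E(u\cap v)+E(u\cup v)\le E(u)+E(v)$.

States are the vertices of the cube $[-1,1]^V$. We give each face of the cube the largest energy of its states, and let $T$ be the antipodal map. The cellular chain complex $C(\Gamma)$ then defines numbers $\Upsilon_k(\Gamma,\mu)$.

Let $\Omega$ be a cell and $\Gamma_m$ a sequence of graphs. Suppose that each node has a position in $\Omega$ and a \emph{tile}, possibly empty. The tiles of $\Gamma_m$ are to form a measurable partition of $\Omega$, with largest volume tending to $0$. We identify a state with the union of its tiles. A \emph{recovery sequence} for $A$ is a sequence of states $v_m\to A$ with $E(v_m)\to P(A)$. We say that $\Gamma_m$ \emph{approximates} $\Omega$ if the following hold.
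\begin{enumerate}
\item[(G1)] Every sequence of states $u_{m_j}$ with bounded energy has a convergent subsequence. If $u_{m_j}\to A$, then $P(A)\le\liminf E(u_{m_j})$.
\item[(G2)] Every set of finite perimeter has a recovery sequence.
\item[(G3)] For every small open coordinate box $Q$ with rational vertices, the nodes positioned in $Q$ form a recovery sequence for $Q\cap\Omega$. They can be ordered so that all initial segments have energy at most $\kappa(\diam Q)+o(1)$ as $m\to\infty$, where $\kappa(r)\to0$ as $r\to0$.
\end{enumerate}
These conditions pass to finite disjoint unions. The next result is proved in the Appendix.

\begin{proposition}\label{converge}
If $\Gamma_m$ approximates $\Omega$, then $\Upsilon_k(\Gamma_m,\mu)\to U_k(\Omega,\mu)$ for every $k$ and every $\mu\geq0$.
\end{proposition}

\section{Min-max on graphs}\label{sec:graphs}

\subsection{An ungraded differential}
Fix a state $v$ and an ordering of the nodes. For a state $u$, let $u^{(i)}$ agree with $v$ on the first $i$ nodes and with $u$ on the others. Collapse the factors of the cube, one after another, to the coordinates of $v$. The resulting chain homotopy $h$ raises dimension by one and satisfies
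\begin{equation}\label{contract}
\partial h+h\partial=1+v\aug.
\end{equation}
Every state of a face appearing in $h\tau$ has the form $u^{(i)}$, for some state $u$ of $\tau$.

Put $\sD=\partial+1+T$. Then $\sD^2=0$ and $\aug\circ\sD=0$. Define
$$\Upsilon(\Gamma,\mu)=\min\{|z|_\mu:\ \sD z=0,\ \aug z=1\}.$$
Let $\beta(\Gamma,\mu)$ be the least $\beta\geq0$ such that every $y$ with $\sD y=0$ and $\aug y=0$ can be written as $y=\sD x$ with $|x|_\mu\le|y|_\mu+\beta$. Truncating $z$ in dimension $k$ gives a $k$-sweep, so
\begin{equation}\label{trunc}
\Upsilon_k(\Gamma,\mu)\le\Upsilon(\Gamma,\nu)+(\nu-\mu)k\qquad\text{for }\nu\geq\mu.
\end{equation}

\begin{lemma}\label{base}
The numbers $\Upsilon$ and $\beta$ are finite, and the following hold.
\begin{enumerate}
\item If the nodes can be ordered so that all initial segments have energy at most $\mu$, then $\Upsilon(\Gamma,\mu)=\beta(\Gamma,\mu)=0$.
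\item If $\Gamma'$ is obtained from $\Gamma$ by deleting edges of total weight $b$, then $\Upsilon(\Gamma,\mu)\le\Upsilon(\Gamma',\mu)+b$ and $\beta(\Gamma,\mu)\le\beta(\Gamma',\mu)+b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v=V$ in \eqref{contract}. On $\ker\aug$, the operator
$$J=\sD h+h\sD=1+(1+T)h+h(1+T)$$
commutes with $\sD$, and $J+1$ raises dimension. Hence $J^{-1}=\sum_i(J+1)^i$, a finite sum. Every $\sD$-cycle $y\in\ker\aug$ equals $\sD hJ^{-1}y$. In particular $z=v+hJ^{-1}\sD v$ is a $\sD$-cycle with $\aug z=1$. This proves finiteness.

In case (1) we have $E(u^{(i)})\le E(u)+\mu$, so $h$ and $J^{-1}$ do not increase $|\cdot|_\mu$. Since $\sD v=v+Tv$ and $E(v)=0$, both numbers vanish. In case (2) the two complexes are the same, and their energies satisfy $E'\le E\le E'+b$.
\end{proof}

The important point in the next lemma is that $\beta$ behaves like a maximum, and not like a sum.

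\begin{lemma}\label{product}
Let $\Gamma=\Gamma_1\sqcup\Gamma_2$. Then, for every $\mu$,
$$\Upsilon(\Gamma)=\Upsilon(\Gamma_1)+\Upsilon(\Gamma_2),\qquad \beta(\Gamma)\le\max_i\beta(\Gamma_i),\qquad \Upsilon_k(\Gamma)\le\Upsilon_k(\Gamma_1)+\Upsilon_k(\Gamma_2).$$
\end{lemma}

\begin{proof}
We omit $\mu$. First consider a single graph, and let $Z=\ker\sD$ and $B=\operatorname{im}\sD=Z\cap\ker\aug$. A basis compatible with $Z$ and with the flag of subspaces $\{|c|\le t\}$ gives a projection $\Pi$ onto $Z$ which does not increase $|\cdot|$. Let $z$ realize $\Upsilon$, and put $\pi=\aug\circ\Pi$. Then $\pi\sD=0$, and $\pi(c)=1$ implies $|c|\geq\Upsilon$. So the operator $z\pi$ does not increase $|\cdot|$ either.

Using a basis of $B$ compatible with the flag, choose a linear right inverse $s:B\to C$ of $\sD$ with $|sy|\le|y|+\beta$. After replacing $s$ by $(1+\Pi)s$, we have $s\sD=1+\Pi$. The operator $H=s(\Pi+z\pi)$ then satisfies
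$$\sD H+H\sD=1+z\pi,\qquad |Hc|\le|c|+\beta.$$

Now $C(\Gamma)=C(\Gamma_1)\otimes C(\Gamma_2)$, and energies add. The involution $x\otimes y\mapsto x\otimes T^{\dim x}y$ preserves dimension, energy and $\aug$. It conjugates $\sD$ to
$$\partial\otimes T+1\otimes\partial+1\otimes1+T\otimes T=\sD_1\otimes T+1\otimes\sD_2,$$
and we work with this form of $\sD$. Let $(z_i,\pi_i,H_i)$ be the above data for $\Gamma_i$, and put
$$z=z_1\otimes z_2,\qquad\pi=\pi_1\otimes\pi_2,\qquad H=H_1\otimes T+z_1\pi_1\otimes H_2.$$
Then $\sD z=0$ and $|z|=\Upsilon(\Gamma_1)+\Upsilon(\Gamma_2)$. Since $T$ commutes with $\sD_2$,
$$\sD H+H\sD=(1+z_1\pi_1)\otimes1+z_1\pi_1\otimes(1+z_2\pi_2)=1+z\pi.$$
So a $\sD$-cycle $c$ satisfies $c=\sD Hc+z\pi(c)$, and hence $\aug c=\pi(c)$. If this number is $1$, then $c$ contains a face $\tau_1\otimes\tau_2$ with $\pi_1(\tau_1)=\pi_2(\tau_2)=1$, which gives $|c|\geq|z|$. If it is $0$, then $c=\sD Hc$ and $|Hc|\le|c|+\max\beta(\Gamma_i)$.

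Finally, if $z_1$ and $z_2$ are instead $k$-sweeps, then $\sD(z_1\otimes z_2)$ has no terms of dimension below $k$. Truncating $z_1\otimes z_2$ gives the last inequality.
\end{proof}

A bound on $\beta$ allows us to reverse \eqref{trunc}.

\begin{lemma}\label{key}
Let $k\geq1$, and suppose that $\beta(\Gamma,\nu)\le\beta$ for all $\nu\geq\mu$. Then there is $\nu\geq\mu$ with
$$\Upsilon(\Gamma,\nu)+(\nu-\mu)k\le\Upsilon_k(\Gamma,\mu)+\beta.$$
\end{lemma}

\begin{proof}
Let $z$ be an optimal $k$-sweep, and put $y=\sD z=(1+T)z_k$. Define $\theta(\nu)=|z|_\mu-(\nu-\mu)k+\beta$, so that $|y|_\nu+\beta\le\theta(\nu)$. For $i=0,1$, let $I_i$ be the set of $\nu\geq\mu$ for which there is a chain $x$ with
$$\sD x=y,\qquad\aug x=i,\qquad|x|_\nu\le\theta(\nu).$$
These sets are closed, because there are finitely many chains. They cover $[\mu,\infty)$ by the definition of $\beta$. The choice $x=z$ shows that $\mu\in I_1$. When $\theta(\nu)<0$, the chain $x$ has no terms of dimension $0$, so $\nu\in I_0$. By connectedness, some $\nu$ belongs to both sets. The sum of the two corresponding chains is a $\sD$-cycle with augmentation $1$. Therefore $\Upsilon(\Gamma,\nu)\le\theta(\nu)$.
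\end{proof}

\subsection{Graphs associated with a cell}
Let $\Omega$ be a cell of size at most $b$. At the cost of a factor $C_n$, assume that its enclosing cube has rational vertices. Choose sets $S_1,S_2,\dots$ such that the pairs $(S_i,P(S_i))$ are dense among all pairs $(A,P(A))$ with $P(A)<\infty$. Take a coordinate grid of side $1/N_m$, where $N_m$ is a multiple of $m!$ so large that $\sum_{i\le m}P(S_i;\bar q)\le1/m$ for every grid cube $q$.

The nodes of $\Gamma_m$ are the non-null atoms of the partition of $\Omega$ generated by the grid and by $S_1,\dots,S_m$. Each atom is its own tile, and is positioned at one of its points off the grid. The edge between two atoms has weight equal to the $\phi$-area of their common reduced boundary. Thus $E(u)=P(u)$, and (G1) and (G2) hold. Any union of atoms in one grid cube has perimeter at most
$$\delta_m=1/m+2nKN_m^{1-n}.$$
A rational box of diameter $r$ is a union of grid cubes for large $m$. Order these cubes lexicographically, and the atoms in each cube arbitrarily. The initial segments then have energy at most $C_nKr^{n-1}+\delta_m$. This proves (G3).

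Fix $\mu>0$ and subdivide the enclosing cube dyadically. The edges between the $2^n$ children of a cube of generation $j$ have total weight at most $C_nb\,2^{-j(n-1)}$. Lemma \ref{base} (1) applies to the subgraphs in the cubes of generation $j_0$, for some $j_0$ with $2^{j_0}\le C_n(1+(b/\mu)^{1/(n-1)})$ and all large $m$. Going up one generation at a time with Lemma \ref{base} (2) and Lemma \ref{product}, we obtain for all $\nu\geq\mu$ and large $m$
\begin{equation}\label{depth}
\beta(\Gamma_m,\nu)\le C_nb\sum_{j\geq0}2^{-j(n-1)}\le C_nb,\qquad \Upsilon(\Gamma_m,\nu)\le C_nb\,2^{j_0}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{additive}]
Put $\mu=\lambda^{1-n}$. Item (1) follows from \eqref{depth}, \eqref{trunc} and Proposition \ref{converge}.

Let $\Gamma_{m,i}$ be the graphs associated with $\Omega_i$. Their disjoint union $\Gamma_m$ approximates $\Omega'=\bigsqcup\Omega_i$. By Lemma \ref{product} and \eqref{depth}, $\beta(\Gamma_m,\nu)\le C_nb$ for $\nu\geq\mu$ and large $m$. Apply Lemma \ref{key} with $Nk$ in place of $k$. With the resulting $\nu$, \eqref{trunc} and Lemma \ref{product} give
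$$\sum_i\Upsilon_k(\Gamma_{m,i},\mu)\le\Upsilon(\Gamma_m,\nu)+(\nu-\mu)Nk\le\Upsilon_{Nk}(\Gamma_m,\mu)+C_nb.$$
We also have $\Upsilon_k(\Gamma_m,\mu)\le\sum_i\Upsilon_k(\Gamma_{m,i},\mu)$. Letting $m\to\infty$ and then $k\to\infty$,
$$F(\Omega',\lambda)\le\sum_iF(\Omega_i,\lambda)\le F(\Omega',\lambda)+C_nb.$$
Restricting sets from $\Omega$ to $\Omega'$ does not increase perimeter. In case (3), regarding a subset of $\Omega'$ as a subset of $\Omega$ adds at most $K\hm^{n-1}(\Sigma)$. We conclude by \eqref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $\Omega$ be the union of the open $n$-simplices of a smooth triangulation of $M$, regarded as a cell, and let $\Gamma_m$ be its graphs. By \eqref{compare}, $F(M,\cdot)-F(\Omega,\cdot)$ is bounded. Below, $C$ depends only on $M$ and the triangulation.

\medskip
\noindent{\bf Step 1.} \emph{We have $U_p(\Omega,0)\le\omega_p(M)\le U_p(\Omega,0)+C$.}

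A $p$-sweepout of $M$ lifts to a continuous equivariant family of sets on a double cover of its parameter space. The vertices of a fine triangulation of this cover give a $p$-sweep in $\mathcal R^\delta$. This proves the first inequality.

For the second, let $Y\subset[-1,1]^V$ be the union of the faces of dimension at most $p$ and energy at most $\Upsilon_p(\Gamma_m,0)$. For large $m$ it is a free $\Z/2$-complex, and $w^p\neq0$ on $Y/T$. Since $\dim Y\le p$, there is an odd continuous map $(\xi_0,\dots,\xi_p):Y\to S^p$. For $y\in Y$, let $A_y$ be the set which on the atom $a$ is given by
$$y_a+(1-|y_a|)\sum_{i=0}^p\xi_i(y)\,x_1^{i+1}>0.$$
This polynomial in the coordinate $x_1$ is never identically zero. So $A_y$ depends continuously on $y$, and $A_{-y}=A_y^c$. The set $A_y$ differs from a state of $Y$ in at most $p$ atoms, and each of these is cut by at most $p+1$ hyperplanes. Hence $y\mapsto\partial A_y$ induces a $p$-sweepout on $Y/T$ with no concentration of mass. Its mass is at most $\Upsilon_p(\Gamma_m,0)+p(p+2)\delta_m+C$, where $C$ is the area of the $(n-1)$-skeleton. Let $m\to\infty$.

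\medskip
\noindent{\bf Step 2.} \emph{Conclusion.}

For every $\mu=\lambda^{1-n}$ we have $U_p(\Omega,0)\le U_p(\Omega,\mu)+\mu p\le F(\Omega,\lambda)+p\lambda^{1-n}$. This gives the upper bound for $\omega_p$.

For the lower bound, fix $\mu>0$. By Lemma \ref{key}, \eqref{depth} and Step 1, there are $\nu_m\geq\mu$ with
$$\Upsilon(\Gamma_m,\nu_m)+(\nu_m-\mu)p\le\omega_p(M)+C+o(1).$$
The $\nu_m$ are bounded, so a subsequence converges to some $\nu\geq\mu$. Since $\Upsilon_k\le\Upsilon$ and $\Upsilon_k$ is $k$-Lipschitz, we obtain $U_k(\Omega,\nu)+\nu p\le\omega_p(M)+C+\mu p$ for every $k$. Therefore
$$\inf_\lambda\big(F(\Omega,\lambda)+p\lambda^{1-n}\big)\le\omega_p(M)+C+\mu p.$$
Let $\mu\to0$.
\end{proof}

\section{The remainder in arbitrary dimension}\label{sec:all}

Theorem 2 follows from the next estimate.

\begin{proposition}\label{flat}
There is $\cc=\cc(n)\geq0$ such that every Euclidean parallelepiped or simplex $S$ satisfies
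$$\big|F(S,\lambda)-\cc|S|\lambda\big|\le C_n(\diam S)^{n-1}\qquad\text{for all }\lambda>0.$$
\end{proposition}

\begin{proof}[Proof of Theorem 2]
For every small $r$, we can triangulate $M$ by $O(r^{-n})$ simplices, each of which is $(1+Cr^2)$-bi-Lipschitz diffeomorphic to a Euclidean simplex of diameter $O(r)$. To see this, embed $M$ isometrically in a Euclidean space. Subdivide a smooth triangulation into uniformly nondegenerate simplices of size comparable to $r$, and replace each by the straight simplex with the same vertices. The straight simplices lie within $Cr^2$ of $M$ and make angles at most $Cr$ with it. So the nearest point projection distorts their metrics by a factor $1+O(r^2)$. Their projections form a triangulation when $r$ is small \cite[\S\S8--9]{Mun}.

The $(n-1)$-skeleton has area $O(1/r)$. Theorem \ref{additive}, \eqref{scale} and Proposition \ref{flat} give
$$F(M,\lambda)=\cc\Vol(M)\lambda+O(\lambda r^2+1/r).$$
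Taking $r=\lambda^{-1/3}$ for large $\lambda$, the error is $O(1+\lambda^{1/3})$. If $M$ is flat, we triangulate a Dirichlet fundamental domain once and for all, and the error is $O(1)$.

Insert these estimates in Theorem 3. We must have $\cc>0$, for otherwise $\omega_p=o(p^{1/n})$. The infimum can then be restricted to $\lambda$ comparable to $p^{1/n}$, and
\begin{equation}\label{legendre}
\inf_{\lambda>0}\big(\cc\Vol(M)\lambda+p\lambda^{1-n}\big)=n\Big(\frac{\cc\Vol(M)}{n-1}\Big)^{\frac{n-1}n}p^{\frac1n}.
\end{equation}
By Theorem A (2), the right-hand side is $a_n\Vol(M)^{\frac{n-1}n}p^{\frac1n}$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
By \eqref{scale} we may assume $\diam S=1$. Let $S$ first be a parallelepiped, and cut $kS$ into $k^n$ translates of $S$. Theorem \ref{additive} and \eqref{scale} give
$$|F(S,k\lambda)/k-F(S,\lambda)|\le C_n.$$
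Since $F$ is monotone, the upper and lower limits of $F(S,t)/t$ as $t\to\infty$ are both within $C_n/\lambda$ of $F(S,\lambda)/\lambda$, for every $\lambda$. So the limit $\cc_S$ exists, and $|F(S,\lambda)-\cc_S\lambda|\le C_n$.

If $S'$ is another parallelepiped, then $kS$ contains $(1-o(1))k^n|S|/|S'|$ disjoint translates of $S'$. Apply Theorem \ref{additive} (2), let $k\to\infty$ and then $\lambda\to\infty$. We get $\cc_S/|S|\geq\cc_{S'}/|S'|$. By symmetry this ratio is a constant $\cc$.

Now let $S$ be a simplex. In suitable affine coordinates, $S=H_1$, where
$$H_i=\{x\in(0,1)^n:\ i-1<x_1+\dots+x_n<i\},\qquad 1\le i\le n.$$
Put $e_i(\lambda)=F(H_i,\lambda)-\cc|H_i|\lambda$. The $H_i$ tile a parallelepiped, so $\sum_ie_i=O(1)$. Point reflections are isometries, so $e_i=e_{n+1-i}$.

Let $n_s$ be the number of points of $\{0,\dots,k-1\}^n$ with coordinate sum $s$. The set $kH_j$ is tiled by translates of the $H_i$, and $H_i$ occurs
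$$N_{ij}=\sum_{s=k(j-1)-i+1}^{kj-i}n_s$$
times. Since $|n_s-n_{s-1}|\le k^{n-2}$, the second differences of $N_{ij}$ in $i$ are $O(k^{n-2})$. Hence $N_{ij}+N_{n+1-i,j}=2\alpha_j+O(k^{n-2})$, with $\alpha_j=O(k^n)$ independent of $i$. Theorem \ref{additive} and the two properties of the $e_i$ now give
$$k^{n-1}e_j(k\lambda)=\sum_iN_{ij}e_i(\lambda)+O(k^n)=O(k^{n-2})\max_i|e_i(\lambda)|+O(k^n).$$
For a fixed large $k=k(n)$, this implies $\max_j|e_j(k\lambda)|\le\frac12\max_i|e_i(\lambda)|+C_n$. The $e_i$ are bounded by $C_n$ on $(0,1]$, by Theorem \ref{additive} (1). So they are bounded by $C_n$ everywhere.
\end{proof}

\section{Wall systems}\label{sec:walls}

From now on $n=2$. Let $\LL$ be the M\"obius band of unordered pairs of distinct points of $\partial\DD$. A \emph{wall system} consists of a finite measure $\mm$ on $\LL$ with smooth positive density, and a smooth family of embedded arcs $\gamma_\ell$ in $\DD$ with endpoints $\ell\in\LL$. We call these arcs \emph{walls} and require the following.
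\begin{enumerate}
\item[(W1)] Two distinct walls meet at most once in $\DD$.
\item[(W2)] The map $(\ell,x)\mapsto(x,T_x\gamma_\ell)$, defined for $x\in\gamma_\ell\cap\DD$, is a diffeomorphism onto $\DD\times\R\mathbb P^1$.
\item[(W3)] All walls have curvature at most $1/10$.
\end{enumerate}
By (W2), the product of $\mm$ and arclength has the form $\rho(x,\theta)\,dx\,d\theta$ with $\rho$ smooth and positive. If $v_\theta$ is a unit vector in the direction $\theta$, put
$$\phi(x,\nu)=\int_{\R\mathbb P^1}|\nu\cdot v_\theta|\,\rho(x,\theta)\,d\theta.$$
We require, finally, that $\phi$ be uniformly comparable to the Euclidean norm. Then $(\DD,\phi)$ is a cell. The area formula gives Crofton's identity
$$P(A)=\int_\LL\#(\gamma_\ell\cap\DD\cap\partial^*A)\,d\mm(\ell).$$

The main result of this section is the following.

\begin{theorem}\label{invariance}
Two wall systems with the same measure $\mm$ define the same function $F(\DD,\cdot)$.
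\end{theorem}

Fix $k$, and let $\ell_1,\ell_2,\dots$ be independent random points with law $\mm/\mm(\LL)$. Almost surely the corresponding walls have distinct endpoints and no triple points. The nodes of $\Gamma_m$ are the crossings of the first $m$ walls, together with $k+1$ extra nodes near each end of each wall, beyond all its crossings. Consecutive nodes on a wall are joined by an edge of weight $w_m=\mm(\LL)/m$. We prove the next lemma in the Appendix.

\begin{lemma}\label{wallapprox}
Almost surely, there are tiles for which $\Gamma_m$ approximates $(\DD,\phi)$.
\end{lemma}

For a face $\tau$ of the cube, let $S_i(\tau)$ be the largest number of sign changes along the $i$-th wall among the states of $\tau$. Put $\tilde E(\tau)=w_m\sum_iS_i(\tau)$. Changing one coordinate of a state affects at most two walls, each by at most two sign changes. Hence
\begin{equation}\label{twoenergies}
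E(\tau)\le\tilde E(\tau)\le E(\tau)+4w_m\dim\tau.
\end{equation}

A \emph{flip} moves one wall across the crossing of two others, when the three bound a triangle met by no other wall. Label each crossing by its pair of walls. Then a flip exchanges two consecutive nodes on each of the three walls and changes nothing else.

\begin{lemma}\label{flip}
If $\Gamma'$ is obtained from $\Gamma$ by a flip, there is an equivariant augmentation-preserving chain map from the $k$-skeleton of $C(\Gamma)$ to $C(\Gamma')$ which increases none of the $S_i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{invariance}]
Use the same points $\ell_i$ for both systems. We get two arrangements of arcs in the disc with the same endpoints, without triple points, in which any two arcs cross at most once. Any two such arrangements are related by isotopies and finitely many flips \cite[\S7]{CIM}. Flips are reversible, so by Lemma \ref{flip} the number $\Upsilon_k$ computed with $\tilde E$ is the same for both. By \eqref{twoenergies}, the numbers computed with $E$ differ by at most $4kw_m$. Lemma \ref{wallapprox} and Proposition \ref{converge} show that the two systems have the same $U_k$, and $k$ was arbitrary.
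\end{proof}

\begin{proof}[Proof of Lemma \ref{flip}]
Write a face as $\tau=\zeta\times y$, where $y$ is a face of the $3$-cube of the three nodes of the triangle. Call $y$ \emph{constant} if it is one of the vertices $\pm(1,1,1)$. Let $S_i'$ be the counts in $\Gamma'$. Define a subcomplex $K(\tau)$ of the cube of $\Gamma'$ as follows. If $y$ is constant, $K(\tau)$ consists of the faces of $\tau$. Otherwise,
$$K(\tau)=\{\zeta'\times y':\ \zeta'\text{ is a face of }\zeta,\ \ S_i'(\zeta'\times y')\le S_i(\tau)\text{ for all }i\}.$$
When $y$ is constant we have $S_i'(\tau)=S_i(\tau)$. So in both cases $S_i'\le S_i(\tau)$ on $K(\tau)$, and $K(\tau)$ increases with $\tau$. Also $K(-\tau)=-K(\tau)$, and $T$ acts freely on the $k$-skeleton. By the equivariant acyclic carrier theorem, it suffices to show that each $K(\tau)$ is acyclic.

This is clear if $y$ is constant, so assume it is not. Filtering $K(\tau)$ by $\dim\zeta'$, it is enough to show that for each face $\zeta'$ of $\zeta$ the permitted faces $y'$ form a contractible complex. Only the three walls of the triangle impose conditions on $y'$.

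Consider one of these walls, and let $(a,b)$ be the signs at its two nodes in the triangle, in their order along the wall. Since $\dim\zeta'\le k$, the face $\zeta'$ has a fixed coordinate on the wall on each side of the triangle. Suppose that the nearest one on the left has sign $e$ and is separated from the triangle by $q$ free coordinates. Put $l=(-1)^qe$, and define $r$ in the same way on the right. The largest number of sign changes along the wall is then a constant depending on $\zeta'$, plus the number of sign changes of $(l,a,b,r)$.

An upper bound on this number, if it can be met, therefore imposes one of three conditions: none, the condition $a=b=l$ (when $l=r$), or an inequality $a\le b$ or $a\geq b$ (when $l\neq r$). The permitted faces are those whose vertices all satisfy the three conditions. The conditions for $\Gamma'$ are those for $\Gamma$ with the inequalities reversed, and the face $y$ satisfies those for $\Gamma$.

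Suppose that some condition has the form $a=b=l$. All conditions of this form have the same sign $l$, because any two share a variable and $y$ satisfies them. So $(l,l,l)$ is permitted, and the permitted complex is a point or an edge.

Suppose now that there are only inequalities. If they form a directed cycle, then so do those for $\Gamma$, which forces $y$ to be constant. Otherwise the permitted complex is one of the following: the cube, two squares with a common edge, a square with an edge attached at one vertex, or a path of three edges. All of these are contractible.
\end{proof}

\section{The remainder on surfaces}\label{sec:surf}

For functions of $\lambda\in(0,\infty)$, write $f\approx f'$ if $f-f'$ is bounded. Let $\mathcal B$ be the additive group of functions modulo this relation. By Theorem \ref{additive}, applied to a triangulation of the pieces, $F$ is additive in $\mathcal B$ when a surface is cut along finitely many smooth curves. We will prove the following.

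\begin{theorem}\label{area}
If $g$ and $g'$ are metrics of equal area on a closed connected surface $M$, then $F((M,g),\cdot)\approx F((M,g'),\cdot)$.
\end{theorem}

Theorem 1 follows from this by a scaling argument.

\begin{proof}[Proof of Theorem 1]
Let $g$ have area $a$. Choose a metric $g_1$ on $M$ of area $a$ which contains a flat cylinder. Lengthen the cylinder to obtain a metric $g_2$ of area $4a$. The added piece can be cut open to a rectangle, so $F(g_2,\lambda)\approx F(g_1,\lambda)+3\cc a\lambda$ by Proposition \ref{flat}. By \eqref{scale} and Theorem \ref{area},
$$2F(g,2\lambda)=F(4g,\lambda)\approx F(g_2,\lambda)\approx F(g,\lambda)+3\cc a\lambda.$$
Thus $e(\lambda)=F(g,\lambda)-\cc a\lambda$ satisfies $|e(2\lambda)|\le\frac12|e(\lambda)|+C$. It is bounded on $(0,1]$, and hence on $(0,\infty)$. Theorem 3 and \eqref{legendre} give $\omega_p=2\sqrt{\cc ap}+O(1)$. Finally, $2\sqrt\cc=a_2=\sqrt\pi$ by Theorem A (3).
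\end{proof}

\subsection{Boundary distance functions}
Parametrize $\partial\DD$ by angle, and use local coordinates $s<t<s+2\pi$ on $\LL$. Call a smooth bounded function $G$ on $\LL$ \emph{admissible} if $\partial_s\partial_tG$ is bounded above and below by positive multiples of $\sin\frac{t-s}2$. In that case put
$$\mm_G=\tfrac12\,\partial_s\partial_tG\,ds\,dt,\qquad\mathcal A(G)=\int_\LL G\,d\mm_G.$$
The straight chords with the measure $\mm_G$ form a wall system. We denote its function $F$ by $F[G]$. If $b$ is compactly supported in a coordinate rectangle, integration by parts gives
\begin{equation}\label{variation}
\mathcal A(G+b)-\mathcal A(G)=\int b\,d(\mm_G+\mm_{G+b}).
\end{equation}

Let $g$ be a metric on $\overline\DD$ which is $C^\infty$-close to the Euclidean metric. It has strictly convex boundary and no conjugate points, and its geodesics satisfy (W1)--(W3). Its boundary distance function $G_g$ is smooth on $\LL$ and depends continuously on $g$ in $C^\infty_{\rm loc}(\LL)$. It is admissible. Indeed, up to bounded factors, $\partial_s\partial_tG_g$ is the product of the sines of the angles between the geodesic and the boundary, divided by the length of the geodesic.

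The measure $\mm_{G_g}$ is half the Liouville measure on unoriented geodesics. By the formulas of Crofton and Santal\'o \cite{San}, the geodesics with this measure induce the $g$-perimeter, and $\mathcal A(G_g)=\frac\pi2{\rm Area}(\DD,g)$. Theorem \ref{invariance} gives
\begin{equation}\label{straight}
F((\DD,g),\cdot)=F[G_g].
\end{equation}

\subsection{Local perturbations}
We use two facts about the group $\mathcal G$ of compactly supported diffeomorphisms of an open rectangle which preserve an area form $\omega=d\alpha$. First, $\mathcal G$ is contractible, by the theorems of Smale \cite{Smale} and Moser \cite{Moser}. Second, each $\psi\in\mathcal G$ satisfies $\psi^*\alpha-\alpha=df$ for a unique compactly supported $f$, and ${\rm Cal}(\psi)=\int f\omega$ is the Calabi homomorphism. Banyaga's theorem \cite{Ban} states that $\ker{\rm Cal}$ equals its own commutator subgroup.

\begin{lemma}\label{local}
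Every $\ell_0\in\LL$ lies in an open coordinate rectangle $R\Subset\LL$ with the following property. For each $C_0$ there is $\eta>0$ such that $F[G+b]\approx F[G]$ whenever $G$ is admissible, $b\in C_c^\infty(R)$, and
$$\|G\|_{C^3(R)}\le C_0,\quad \inf_R\partial_s\partial_tG\geq C_0^{-1},\quad\|b\|_{C^2}\le\eta,\quad\mathcal A(G+b)=\mathcal A(G).$$
\end{lemma}

\begin{proof}
Rotate the disc so that $\ell_0$ is horizontal, and regard non-vertical chords as graphs of affine functions $\ell(x)$. Choose $R$ and $x_0>0$ so that the graphs over $[-x_0,x_0]$ of all $\ell\in\bar R$ lie in $\DD$. Let $\mathcal G$ be the above group for $R$ and $\omega=\partial_s\partial_tG\,ds\wedge dt$.

\medskip
\noindent{\bf Step 1.} \emph{Bent walls.}

Fix smooth functions $\chi_1,\chi_2$ which increase from $0$ to $1$, and whose derivatives are supported in $(-x_0,0)$ and $(0,x_0)$ respectively. Given $\psi_1,\psi_2\in\mathcal G$, replace each chord $\ell\in R$ by the graph of
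$$\ell+\chi_1\,(\psi_1\ell-\ell)+\chi_2\,(\psi_2\psi_1\ell-\psi_1\ell).$$
Leave the other chords unchanged, and keep the measure $\mm_G$ on the labels $\ell$. We claim that this is a wall system if $\psi_1,\psi_2$ are $C^1$-close to the identity, with closeness depending only on $R$ and the $\chi_i$.

Condition (W3) is clear. For (W2), note that for each $x$ the map from the coefficients of $\ell$ to the height and slope at $x$ is a $C^1$-small perturbation of a linear isomorphism. For (W1), take two non-vertical walls and divide their difference by the distance between their coefficients. The result is $C^1$-close on $[-1,1]$ to a function $a_0+a_1x$ with $a_0^2+a_1^2=1$. It is strictly monotone if $|a_1|\geq1/3$, and has no zero otherwise. Vertical chords meet each graph at most once.

The wall labelled by $\ell\in R$ has the left endpoint of $\ell$ and the right endpoint of $\psi_2\psi_1\ell$. This relabelling is a diffeomorphism of $\LL$. Since the $\psi_i$ preserve $\mm_G$, the norm $\phi$ changes only on a compact subset of $\DD$. This proves the claim. Write $F(\psi_1,\psi_2)$ for the function $F$ of this system.

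\medskip
\noindent{\bf Step 2.} \emph{A homomorphism.}

The measure on pairs of endpoints depends only on $\psi_2\psi_1$. By Theorem \ref{invariance}, so does $F(\psi_1,\psi_2)$. On the other hand, the norm $\phi$ on $\{x<0\}$ depends only on $\psi_1$. The norm on $\{x>0\}$ depends only on $\psi_2$, as we see by using $\psi_1\ell$ as the label. Cutting the disc along $x=0$ gives
$$F(\psi_1,\psi_2)+F(1,1)\approx F(\psi_1,1)+F(1,\psi_2).$$
So the class $e(\psi)\in\mathcal B$ of $F(\psi,1)-F(1,1)$ satisfies
\begin{equation}\label{hom}
e(\psi_2\psi_1)=e(\psi_1)+e(\psi_2)
\end{equation}
for $\psi_1,\psi_2$ in a $C^1$-neighborhood $\mathcal N$ of the identity, whose size does not depend on $G$.

For a smooth path $\psi_\theta$ in $\mathcal G$ starting at the identity, form the sum $\sum_ie(\psi_{\theta_{i+1}}\psi_{\theta_i}^{-1})$ over a fine subdivision. By \eqref{hom}, it is unchanged by refining the subdivision. By \eqref{hom} on the squares of a fine grid, it is unchanged by homotopies with fixed endpoints. It is additive under concatenation. Since $\mathcal G$ is contractible, we obtain a homomorphism $\tilde e:\mathcal G\to\mathcal B$. It agrees with $e$ on endpoints of paths in $\mathcal N$, again by \eqref{hom}. As $\mathcal B$ is abelian, Banyaga's theorem shows that $\tilde e$ vanishes on $\ker{\rm Cal}$.

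\medskip
\noindent{\bf Step 3.} \emph{The map associated with $b$.}

Put $G'=G+b$ and $\omega'=\partial_s\partial_tG'\,ds\wedge dt$. Define $\Lambda(s,t)=(s,t_1)$ and $\Lambda'(s,t)=(s_1,t)$ by
$$\partial_sG(s,t_1)=\partial_sG'(s,t),\qquad\partial_tG(s_1,t)=\partial_tG'(s,t).$$
For small $\eta$ these are compactly supported diffeomorphisms of $R$, $C^1$-close to the identity, and both pull $\omega$ back to $\omega'$. So $\psi=\Lambda'\Lambda^{-1}$ belongs to $\mathcal G$. Replacing $b$ by $\theta b$, $0\le\theta\le1$, joins it to the identity within $\mathcal N$.

In the system given by $(\psi,1)$, the wall labelled by $\Lambda(s,t)$ has endpoints $(s,t)$. Its measure on pairs of endpoints is therefore $\mm_{G'}$. By Theorem \ref{invariance}, $\tilde e(\psi)$ is the class of $F[G']-F[G]$.

Take the primitive $\alpha=\partial_tG\,dt=dG-\partial_sG\,ds$ of $\omega$. Then
$$\Lambda'^*\alpha-\Lambda^*\alpha=\partial_tG'\,dt-d(G\circ\Lambda)+\partial_sG'\,ds=d(G'-G\circ\Lambda).$$
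Hence $\psi^*\alpha-\alpha=df$ with $f=G'\circ\Lambda^{-1}-G$, which has compact support. It follows that
$${\rm Cal}(\psi)=\int_RG'\omega'-\int_RG\omega=2\big(\mathcal A(G')-\mathcal A(G)\big)=0.$$
By Step 2, $F[G']\approx F[G]$.
\end{proof}

\subsection{From local to global perturbations}

\begin{lemma}\label{disc}
Let $g$ be a metric on $\overline\DD$ close to the Euclidean one, and let $K\subset\DD$ be compact. If $g_0,g_1$ are sufficiently $C^\infty$-close to $g$, agree outside $K$ and have equal areas, then $F((\DD,g_0),\cdot)\approx F((\DD,g_1),\cdot)$.
\end{lemma}

\begin{proof}
Write $G_0,G_1$ for the boundary distance functions. Geodesics between nearby boundary points miss $K$. So $G_1-G_0$ is supported in a fixed compact subset of $\LL$, and it is as small as we wish in $C^3$.

Cover this compact set by rectangles $R_1,\dots,R_N$ from Lemma \ref{local}. Since $\LL$ is connected, we can arrange that $R_i\cap R_{i+1}\neq\emptyset$, allowing repetitions. Take a subordinate partition of unity $\chi_i$ on the compact set, and nonzero functions $0\le b_i\in C_c^\infty(R_i\cap R_{i+1})$. Put $G^0=G_0$, $G^N=G_1$, and
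$$G^i=G_0+(\chi_1+\dots+\chi_i)(G_1-G_0)+t_ib_i\qquad(0<i<N).$$
By \eqref{variation}, there are small numbers $t_i$ such that $\mathcal A(G^i)=\mathcal A(G_0)$. This equality also holds for $i=N$, because the areas agree. Each $G^i-G^{i-1}$ is small and supported in $R_i$. Lemma \ref{local} gives $F[G^i]\approx F[G^{i-1}]$, and we conclude by \eqref{straight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
By Moser's theorem \cite{Moser}, we may assume that the two metrics have the same area density. They can then be written as $g$ and $g(e^B\cdot,\cdot)$, where $B$ is symmetric and trace-free. Using the path $g(e^{\theta B}\cdot,\cdot)$, it is enough to prove the theorem for a fixed $g$ and all sufficiently small $B$.

Cover $M$ by small geodesic discs $D_i$ of $g$. After rescaling, each is close to the Euclidean disc, and rescaling preserves the relation $\approx$ by \eqref{scale}. Let $\chi_i$ be a subordinate partition of unity, and put
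$$g_i=g\big(e^{(\chi_1+\dots+\chi_i)B}\cdot,\cdot\big).$$
The metrics $g_{i-1}$ and $g_i$ have the same area density and agree outside the support of $\chi_i$. Lemma \ref{disc} applies on $D_i$ when $B$ is small. Cutting along $\partial D_i$, we get $F((M,g_i),\cdot)\approx F((M,g_{i-1}),\cdot)$. The first of these metrics is $g$ and the last is $g(e^B\cdot,\cdot)$.
\end{proof}

\appendix
\section{Technical lemmas}

\subsection{Convergence of the min-max values}
Let $\Gamma_m$ approximate $\Omega$. A chain is \emph{within $\rho$ of $A$} if all states of its faces are. The energy $E(c)$ of a chain is the largest energy of its faces. In this subsection, a cycle is a homogeneous chain $c$ with $\partial c=0$ and $\aug c=0$.

\begin{lemma}\label{fill}
Given $L,\eta,\rho'>0$, there is $\rho>0$ such that the following holds for all large $m$. If $P(A)\le L$ and $c$ is a cycle within $\rho$ of $A$, then $c=\partial c'$ for a chain $c'$ within $\rho'$ of $A$ with $E(c')\le E(c)+\eta$.
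\end{lemma}

\begin{proof}
Since $\{P\le L\}$ is compact, it suffices to prove this for one set $A$ and all sufficiently small $\rho$, with $\rho'=2\rho$ and $m\geq m_0(\rho)$. We may also replace $\eta$ by $14\eta$ in the conclusion.

The measure $P(A;\cdot)$ is finite and has no atoms. Cover $\Omega$ by small rational boxes $Q_1,\dots,Q_N$ such that
$$\kappa(\diam Q_i)\le\eta,\qquad P(A;\bar Q_i)\le\eta,\qquad\sum_iP(A;\partial Q_i)\le\eta.$$
The last condition is achieved by enlarging each box slightly, since there are infinitely many enlargements with disjoint boundaries. By (G3), $P(Q_i)\le\eta$. Let $v=v_m$ be a recovery sequence for $A$, and let $q_i$ be the set of nodes positioned in $Q_i$. Order the nodes by listing the blocks
$$q_1\setminus v,\ \dots,\ q_N\setminus v,\ \ q_1\cap v,\ \dots,\ q_N\cap v,$$
each in the order given by (G3), and omitting repetitions. Let $c'=hc$, with $h$ as in \eqref{contract}. Passing from $u$ to $u^{(j)}$ does not increase the distance to $v$. So $c'$ is within $2\rho$ of $A$ for large $m$.

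It remains to bound $E(u^{(j)})-E(u)$. Processing the block $q_i\setminus v$ replaces the current state $u$ by $u\cap a_i$, where $a_i=v\cup q_i^c$. We have $E(a_i)\le E(v)+E(q_i)-E(v\setminus q_i)$. By (G1), (G3) and \eqref{submod},
$$\limsup_mE(a_i)\le P(A\cup Q_i^c)+2P(A;\partial Q_i)\le4\eta.$$
If $u$ is within $2\rho$ of $A$, then $u\cup a_i$ is within $3\rho$ of $A\cup Q_i^c$ for large $m$. For small $\rho$ and large $m$, (G1) therefore gives $E(u\cup a_i)\geq P(A\cup Q_i^c)-\eta/N$. Hence
$$E(u\cap a_i)-E(u)\le E(a_i)-E(u\cup a_i)\le2P(A;\partial Q_i)+2\eta/N.$$
Processing only part of the block produces $u\cap(a_i\cup s^c)$, where $s$ is an initial segment of $q_i$. This adds at most $E(a_i)+E(s)\le6\eta$. The blocks $q_i\cap v$ are handled by taking complements. The completed blocks add at most $8\eta$ in total, and at any time at most one block is incomplete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{converge}]
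We first show $U_k\le\liminf\Upsilon_k(\Gamma_m)$. Pass to a subsequence realizing the lower limit, which we may assume finite. The optimal $k$-sweeps then use only faces with energy at most some $L$.

Fix $\delta,\eta>0$. By (G1), for large $m$ every state $u$ with $E(u)\le L$ is within $\delta/3$ of a set $A(u)$ with $P(A(u))\le E(u)+\eta$. We choose $A(u^c)=A(u)^c$. For large $m$, the faces of dimension at most $k$ have diameter less than $\delta/3$ and are permuted freely by $T$. To each such face of energy at most $L$, assign the complex of all tuples formed from the sets $A(u)$ of its states. This is an equivariant acyclic carrier into $\mathcal R^\delta$. The chain map it carries takes $k$-sweeps to $k$-sweeps and adds at most $\eta$ to energies. This proves the inequality.

Conversely, assume $U_k<\infty$, let $0<\eta<1$, and put $L=U_k+\mu k+1$. Put $\rho_k=1$, and choose $\rho_{k-1},\dots,\rho_0$ successively so that Lemma \ref{fill} holds with $(\rho,\rho')=(2\rho_{j-1},\rho_j)$. Take $\delta\le\min\rho_j$ and a $k$-sweep $z$ in $\mathcal R^\delta$ with $|z|_\mu\le U_k+\eta$. It involves finitely many sets, all of perimeter at most $L$.

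For large $m$, (G2) assigns equivariantly to each of these sets $A$ a state within $\rho_0$ of it, with energy at most $P(A)+\eta$. We extend this to a chain map $f$ on the tuples of $z$, their subtuples and their images under $T$. Proceed by induction on dimension, making one choice in each $T$-orbit. For a $j$-dimensional tuple $\tau$ with first entry $A_0$, the cycle $f(\partial\tau)$ is within $2\rho_{j-1}$ of $A_0$. Lemma \ref{fill} provides $f(\tau)$ within $\rho_j$ of $A_0$, with energy at most $E(\tau)+(j+1)\eta$. Then $f(z)$ is a $k$-sweep, and $\Upsilon_k(\Gamma_m)\le U_k+(k+2)\eta$.
\end{proof}

\subsection{Graphs of wall systems}

\begin{proof}[Proof of Lemma \ref{wallapprox}]
Almost surely $w_m\sum_{i\le m}\delta_{\ell_i}\to\mm$ weakly, and the law of large numbers holds for the countably many integrable functions used below. It follows that $w_m^2$ times the counting measure of the crossings converges weakly, with its total mass, to a finite measure $\varpi$ on $\DD$. This measure has a positive continuous density. We can therefore give the crossings tiles of equal $\varpi$-measure, in such a way that the map sending each tile to its crossing converges in measure to the identity. The extra nodes get empty tiles. If $S$ has null boundary, then uniformly in the state $u$,
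$$\varpi(u\triangle S)=w_m^2\,\#\{\text{crossings where $u$ and $S$ disagree}\}+o(1).$$

\medskip
\noindent{\bf Condition (G1).} Let $E(u_m)\le L$. Along each sampled wall, extend the indicator of $u_m$ to a function $f_i$ with values in $\{0,1\}$ which jumps once on each edge whose ends disagree, and nowhere else. Fix a compact set $D'\subset\DD$ and a grid of small side $r$. For a grid square $q$ meeting $D'$, let $q^*$ be the concentric square of side $100r$. Let $J(q)$ be $w_m$ times the number of jumps of all the $f_i$ in $q^*$. Then $\sum_qJ(q)\le CL$. Constants here may depend on $D'$.

We claim that, for large $m$, there is $s_q\in\{0,1\}$ such that the walls on which $f_i\not\equiv s_q$ in $q$ have total weight at most $CJ(q)$. The walls meeting $q$ have total weight at most $Cr$. Those whose direction there lies in a given interval of length $\pi/10$ have weight at least $cr$. So the claim is trivial if $J(q)\geq cr$.

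Otherwise, call a wall \emph{quiet} if it meets $q$ and has no jump in $q^*$. There is a quiet wall in each of the three intervals of directions centered at $0$, $\pi/3$ and $2\pi/3$. By (W3), these three walls cross each other in $q^*$, and every other quiet wall crosses one of them in $q^*$. Two walls carry the same value at their crossing. So all quiet walls have the same value $s_q$, and the remaining walls through $q$ have weight at most $J(q)$. This proves the claim.

Let $S_{m,r}$ be the union of the squares with $s_q=1$. Summing over $q$, we obtain
$$\varpi\big((u_m\triangle S_{m,r})\cap D'\big)+w_m\sum_i\int_{\gamma_{\ell_i}\cap D'}|f_i-1_{S_{m,r}}|\le CLr+o(1).$$
For each $r$ there are finitely many possible sets $S_{m,r}$. Take a sequence $r\to0$ and an exhaustion of $\DD$. Along a diagonal subsequence, each $S_{m,r}$ is eventually a fixed set $S_r$. It follows that $u_m$ converges to a set $A$, and that $S_r\to A$ on $D'$.

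Let $\xi(x,\theta)$ be a smooth compactly supported field on $\DD\times\R\mathbb P^1$, with values in the line $\theta$ and with $|\xi|\le1$. It restricts to a tangent field on every wall, and
$$w_m\sum_i\int_{\gamma_{\ell_i}}f_i\operatorname{div}_{\gamma_{\ell_i}}\xi\le E(u_m).$$
Replace $f_i$ by $1_{S_r}$, let $m\to\infty$, and then let $r\to0$. We get
$$\int_A\operatorname{div}X=\int_\LL\int_{\gamma_\ell\cap A}\operatorname{div}_{\gamma_\ell}\xi\ d\mm(\ell)\le\liminf E(u_m),\qquad X(x)=\int\xi(x,\theta)\rho(x,\theta)\,d\theta.$$
The norm $\phi(x,\cdot)$ is the support function of the set of possible values of $X(x)$. So the supremum of the left-hand side over $\xi$ is $P(A)$. This proves (G1).

\medskip
\noindent{\bf Conditions (G2) and (G3).} Let $A$ be the intersection of $\DD$ with a rational polygonal region. The states formed by the nodes in $A$ converge to $A$. Their energy is at most $w_m\sum_i\#(\gamma_{\ell_i}\cap\DD\cap\partial A)$, which tends to $P(A)$ by Crofton's identity. By (G1), they form a recovery sequence. Every set of finite perimeter in $\DD$ is a limit of such sets with convergence of Euclidean perimeters. By Reshetnyak's continuity theorem, $P$ converges as well. A diagonal argument gives (G2).

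Finally, order the nodes in a box $Q$ by increasing $|x|$. By (W3), $|x|^2$ is strictly convex along each wall. So an initial segment meets each wall in the nodes of $Q$ which lie in some subarc. Its energy is at most
$$P(Q)+2\,\mm\{\ell:\gamma_\ell\cap Q\neq\emptyset\}+o(1)\le3P(Q)+2\,\mm\{\ell:\gamma_\ell\cap\DD\subset Q\}+o(1).$$
Both terms on the right tend to $0$ uniformly with $\diam Q$. This proves (G3).
\end{proof}

\end{document}
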